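\documentclass[12pt,reqno]{amsproc}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\row}{\mathrm{row}}
\begin{document}

\centerline{\Large\bf Free Entropy and Hyperbolic Volume:}
\medskip
\centerline{\Large\bf the Factors of Lattices in $PSL_2(\mathbb C)$}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract:} We prove that the 1-bounded entropy of the II$_1$ factor of a lattice in $PSL_2(\mathbb C)$ is at least a universal positive multiple of its covolume. It follows that every such factor has trivial fundamental group, and that the lattices with a given factor have bounded covolume. In particular, closed hyperbolic 3-manifolds give infinitely many non-isomorphic factors.

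\medskip
\noindent\textbf{Keywords:} 1-bounded entropy, II$_1$ factor, hyperbolic 3-manifold

\medskip
\noindent\textbf{Mathematics Subject Classification:} Primary 46L10; Secondary 46L54, 22E40

\section{Introduction}

Voiculescu \cite{Vo} showed that the size of the space of matricial microstates of a finite von Neumann algebra restricts its structure. Counting microstates up to unitary conjugation leads to invariants of the algebra: the upper free orbit dimension of Hadwin and Shen \cite{HS1}, and the 1-bounded entropy $h$ of Hayes \cite{Ha}, which grew out of the work of Jung \cite{Ju}.

We apply $h$ to the isomorphism problem for the factors of lattices. Cowling and Haagerup \cite{CH} distinguished lattices in $Sp(n,1)$ for different $n$, but their invariant depends only on the ambient Lie group. The torsion-free non-cocompact lattices in $PSL_2(\mathbb R)$ are free groups. By the recent preprint \cite{OAI}, they all have the same factor $M$, and its fundamental group $\mathcal F(M)=\{t>0:M^t\cong M\}$ is all of $\mathbb R_{>0}$; see \cite{Sh3} for cocompact Fuchsian groups. The first factors with trivial fundamental group are due to Popa \cite{Po}.

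For a lattice $\Gamma$ in $PSL_2(\mathbb C)$, a theorem of Shlyakhtenko \cite{Sh2} gives $h(L\Gamma)<\infty$, so $L\Gamma$ is not a free group factor. To our knowledge, $\mathcal F(L\Gamma)$ was not known for any such lattice, and no two of them were known to have non-isomorphic factors. Our main result applies to all these lattices, cocompact or not, with or without torsion.

\medskip
\noindent\textbf{Theorem 5.1:} There is $c>0$ such that every lattice $\Gamma$ in $PSL_2(\mathbb C)$ satisfies
$$c\cdot\vol(\Gamma\backslash\mathbb H^3)\le h(L\Gamma)<\infty .$$

Both questions are settled by this estimate (see \textbf{Theorems 6.1 and 6.2}). We have
$$\mathcal F(L\Gamma)=\{1\}$$
for every lattice $\Gamma$, and the finite index subgroups of $\Gamma$ have infinitely many non-isomorphic factors. Moreover, a given factor arises from only finitely many conjugacy classes of arithmetic lattices.

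The counting in the lower bound resembles the method by which Hadwin and Shen treated orthogonal sums \cite[Lemma 4.7 and Sublemmas 4.3.3--4.3.5]{HS2}. One takes a measured family of microstates and shows that the approximate intertwiners lie near a set of small covering number. This bounds the measure of the parameters giving nearly the same microstate, and so forces many different microstates. In \cite{HS2} the parameter is a conjugating unitary. Since $h$ ignores conjugation, we need another family.

Shlyakhtenko \cite{Sh1}, following a suggestion of Guionnet, moved microstates by free diffusions along $\ell^2$-cocycles. Flows driven by conjugates of a free element are also the main tool in \cite{OAI}. Our groups have no non-inner $\ell^2$-cocycles. They do have approximate ones, reflecting the fact that zero is in the spectrum of the Laplacian on 1-forms of $\mathbb H^3$ \cite{Do}. Diffusion along these produces a connection with small curvature. The main new step removes that curvature exactly, by a perturbation which is small in operator norm. As in Nash's embedding method \cite{Na}, the quadratic term of an oscillating perturbation cancels the error. Gaussian concentration then takes the place of the Haar volume estimate of \cite{HS2}; concentration was applied to 1-bounded entropy in \cite{HJNS}.

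Section 2 collects definitions and two basic estimates. Section 3 represents 2-forms on $\mathbb H^3$ by wedge products of almost closed 1-forms. Section 4 constructs a flat connection and the associated cocycle. The entropy is estimated in Section 5, and Section 6 contains the applications.

\section{Definitions and preliminaries}

The letter $C$ and the constants implied by $O(\cdot)$ are absolute, unless a subscript indicates otherwise.

\subsection{Orbit coverings and 1-bounded entropy}

Let $\tau_k$ be the normalized trace on $M_k(\mathbb C)$, and put $\|(A_i)\|_2^2=\sum_i\tau_k(A_i^*A_i)$. The $\omega$-orbit ball around a tuple $B$ consists of the tuples $A$ such that $\|A-wBw^*\|_2<\omega$ for some unitary $w$. Let $\nu_{\rm orb}(\Omega,\omega)$ be the least number of such balls needed to cover $\Omega$.

\begin{definition}
Let $x$ be a finite tuple of unitaries generating a II$_1$ factor $M$. For an open neighborhood $\mathcal O$ of its $*$-distribution, let $\Omega_k(\mathcal O)$ be the set of tuples in $M_k(\mathbb C)$ with $*$-distribution in $\mathcal O$ whose real and imaginary parts have norm at most $2$. Then
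$$h(M)=\sup_{\omega>0}\ \inf_{\mathcal O}\ \limsup_{k\to\infty}\frac{\log\nu_{\rm orb}(\Omega_k(\mathcal O),\omega)}{k^2}.$$
\end{definition}

We use the following known facts.
\begin{itemize}
\item[(E1)] $h(M)$ does not depend on $x$ \cite[Theorem A.9]{Ha}.
\item[(E2)] $h(M^t)=t^{-2}h(M)$ for $t>0$ \cite[Proposition 1.3]{HJK}.
\item[(E3)] If an ICC group $\Gamma$ is finitely presented and sofic, and $\beta_1^{(2)}(\Gamma)=0$, then $h(L\Gamma)<\infty$ (\cite{Sh2} and \cite[Proposition A.16]{Ha}).
\end{itemize}

\subsection{Hyperbolic space}

Let $\mathbb H^3=\{(z_1,z_2,y):y>0\}$, with metric $y^{-2}(dz_1^2+dz_2^2+dy^2)$ and base point $o=(0,0,1)$. Let $G=PSL_2(\mathbb C)$. For $g\in G$ and a function $\varphi$ on $\mathbb H^3$, put
$$\varphi_g=\varphi\circ g^{-1},\qquad c_g=d(z_1\circ g^{-1}).$$
At a point $x$, the element $g$ determines an oriented orthonormal frame $(e_1,e_2,e_3)$, namely the image under $g$ of the frame $(y\partial_1,y\partial_2,y\partial_y)$ at $g^{-1}x$. We have $c_g=y_g\,e_1^\flat$.

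Since $G$ is unimodular, we can normalize its Haar measure so that, for each $x$, the map $g\mapsto(g^{-1}x,(e_1,e_2,e_3))$ carries it to the product of hyperbolic volume and the uniform probability on frames. The covolume of a lattice $\Gamma$ is then $\vol(\Gamma\backslash\mathbb H^3)$.

\begin{definition}
For $0<\eta\le1$, an $\eta$-cutoff is a function $0\le\varphi\in C_c^\infty(\mathbb H^3)$ with
$$\int\varphi^2y^2\,d\vol=1,\qquad\int|d\varphi|^2y^2\,d\vol\le\eta^2 .$$
\end{definition}

Cutoffs exist for every $\eta$, because $y^2d\vol=dz_1dz_2\,dy/y$. Indeed, take $\varphi=\varphi_1(z)\varphi_2(\log y)$, and dilate first $\varphi_2$ and then $\varphi_1$, preserving their $L^2$-norms. For any cutoff and any $x$,
\begin{equation}
\varphi_g(x)^2y_g(x)^2\,dg\ \text{ induces the uniform probability on the frames at }x.\tag{2.2.1}
\end{equation}

\subsection{Connections}

Forms with values in a von Neumann algebra are assumed smooth for the operator norm. We write $\|\omega\|$ for the supremum of the norms of the values of $\omega$ on orthonormal vectors. For a family $w=(w_g)_{g\in G}$ of forms, put
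$$\|w\|_{\row}=\sup_{\mathbf v}\Big\|\int_Gw_g(\mathbf v)w_g(\mathbf v)^*\,dg\Big\|^{1/2},$$
where $\mathbf v$ runs over orthonormal tuples at all points.

Let $I_p$ be the homotopy operator of the Poincar\'e lemma for the geodesic contraction to $p$. Then $dI_p+I_pd=1$ in positive degrees. Transversal Jacobi fields grow like $\sinh r$, and $\int_0^r\sinh s\,ds\le\sinh r$. Hence $\|I_p\omega\|\le\|\omega\|$ in degrees $2$ and $3$.

A \emph{connection} is a skew-adjoint 1-form $A$. Its curvature is $F=dA+A\wedge A$, and $d_A=d+[A,\cdot\,]$, with the graded commutator. The unitary $P(x,p)$ is the parallel transport of $d+A$ along the geodesic from $p$ to $x$. Put
$$F^p(x)=P(p,x)F(x)P(x,p).$$

\begin{lemma}
Suppose $\|F\|\le\varepsilon$. Then, for all $x,x',p$:
\begin{enumerate}
\item[(i)] $(d_x+A(x))P(x,p)=a(x,p)P(x,p)$, where $\|a(\cdot,p)\|\le\varepsilon$;
\item[(ii)] $\|P(x,x')P(x',p)-P(x,p)\|\le\varepsilon\,d(x,x')$;
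\item[(iii)] $\|F^p\|\le\varepsilon$ and $\|dF^p\|\le C\varepsilon^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $P=P(\cdot,p)$. The connection $A^p=P^{-1}(dP+AP)$ has curvature $F^p$ and vanishes on radial vectors. Thus $I_pA^p=0$ and $I_p(A^p\wedge A^p)=0$, so $A^p=I_pF^p$. This gives $\|A^p\|\le\varepsilon$, which is (i). The unitary $P(p,x)P(x,x')P(x',p)$ is the transport of $A^p$ from $x'$ to $x$, which gives (ii). Part (iii) follows from the Bianchi identity $dF^p=-[A^p,F^p]$.
\end{proof}

\subsection{Free white noise}

Let $(\mathcal N,\tau)$ be generated by the free semicircular system $s(\xi)$, $\xi\in L^2(G;\ell^2_{\mathbb R})$. Left translation defines a trace preserving action $\sigma$ of $G$ on $\mathcal N$. Pairing the coordinates of $\ell^2_{\mathbb R}$ gives mutually free circular white noises $Z_1,Z_2,\ldots$ on $G$. For disjoint sets $\Delta$ of finite measure, the $Z_l(\Delta)$ are $*$-free circular elements of variance $|\Delta|$. Let $\mathcal N_l$ be generated by $Z_1,\ldots,Z_l$, and let $E_l$ be the conditional expectation onto it.

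For compactly supported step functions $X,X':G\to\mathcal N_{l-1}$, the integral
$$Y=\int X(g)\,dZ_l(g)\,X'(g)$$
is a finite sum. Its \emph{size} is $\|\int XX^*\,dg\|^{1/2}\sup_g\|X'(g)\|$. By Lemma 2.2(i), the integral and the estimates below extend by approximation to norm continuous $X,X'$ with $X$ compactly supported. For two integrals against $Z_l$, freeness gives $E_{l-1}Y=E_{l-1}(Y\tilde Y)=0$ and
\begin{equation}
E_{l-1}(Y\tilde Y^*)=\int X\,\tau(X'\tilde X'^*)\,\tilde X^*\,dg,\qquad
E_{l-1}(Y^*\tilde Y)=\int X'^*\,\tau(X^*\tilde X)\,\tilde X'\,dg.\tag{2.4.1}
\end{equation}

The next lemma is a variant of the operator norm martingale inequality of Biane and Speicher \cite{BS}.

\begin{lemma}
Let $l$ run over a set of $N$ indices.
\begin{enumerate}
\item[(i)] If $Y_l$ is an integral against $Z_l$ of size at most $r_l$, then $\|\sum Y_l\|\le2(\sum r_l^2)^{1/2}$.
\item[(ii)] If each of $Y_l,\tilde Y_l$ is an integral against $Z_l$ of size at most $1$, or the adjoint of one, then
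$$\Big\|\sum_l\big(Y_l\tilde Y_l-E_{l-1}(Y_l\tilde Y_l)\big)\Big\|\le8\sqrt N.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $Y_l=\sum_{j\ge1}X_j\zeta_jX_j'$. Here the $\zeta_j$ are standard circular elements, $*$-free from each other and from $\mathcal N_{l-1}$, with $\sum X_jX_j^*\le r_l^2$ and $\|X_j'\|\le1$. By convexity and the Russo--Dye theorem, we may assume that all $X_j'$ are unitary.

Take another such circular element $\zeta_0\in\mathcal N_l$, coming from an unused subset of $G$, and put
$$Y_l^\pm=Y_l\pm\Big(r_l^2-\sum X_jX_j^*\Big)^{1/2}\zeta_0.$$
This is an operator-valued circular element over $\mathcal N_{l-1}$, and both its covariance maps are $a\mapsto r_l^2\tau(a)$. The covariances determine the distribution \cite{Sp}. So $Y_l^\pm$ is circular of variance $r_l^2$ and $*$-free from $\mathcal N_{l-1}$. Consequently $\sum Y_l^+$ and $\sum Y_l^-$ are circular of variance $\sum r_l^2$. Their average is $\sum Y_l$, and (i) follows.

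(ii) We decouple. Adjoin free copies $\hat Z_l$ of the noises. Then $Z_l'=(Z_l+\hat Z_l)/\sqrt2$ and $Z_l''=(Z_l-\hat Z_l)/\sqrt2$ are again mutually free noises. Keeping all coefficients, replace $Z_l$ by $Z_l'$ in $Y_l$, and by $Z_l''$ in $\tilde Y_l$. Call the results $Y_l'$ and $\tilde Y_l''$. Then
$$Y_l\tilde Y_l-E_{l-1}(Y_l\tilde Y_l)=2E_{\mathcal N}(Y_l'\tilde Y_l'').$$
Order the noises as $Z_1',Z_1'',Z_2',\ldots$. Since $\|Y_l'\|\le2$, the product $Y_l'\tilde Y_l''$ or its adjoint is an integral against $Z_l''$ of size at most $2$. The proof of (i) also allows some summands to be replaced by their adjoints, so (ii) follows.
\end{proof}

\section{Two-forms as averages of wedge products}

In this section we write a bounded, almost closed 2-form as an exact form plus an average of products $c_g\wedge\Psi_gF$, up to a small error. The point is that the $\Psi_gF$ are almost closed in the row norm.

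All operators in this section have real scalar kernels and finite propagation, and they act continuously on smooth forms with values in any Banach space. Fix a smooth even function $\chi:\mathbb R\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $K\ge1$ put $\chi_K(t)=\chi(t/K)$.

\subsection{Polar coordinates}

Identify a 2-form $F$ with the vector field $B$ given by $F=\iota_B\vol$. Then $dF=(\dv B)\vol$.

Fix $x$, and let $\mathbb S$ be the unit sphere of $T_x\mathbb H^3$, with its probability measure. For $\mathbf n\in\mathbb S$ and $t\in\mathbb R$, identify the tangent space at $\exp_x(t\mathbf n)$ with $T_x\mathbb H^3$ by Levi-Civita transport. At that point write $B=b\,\mathbf n+B^\top$, with $B^\top\perp\mathbf n$. Define two vector-valued endomorphisms of $\mathbf n^\perp$ by
$$m(t,\mathbf n)v=(\nabla_vB)^\top+b\,v,\qquad m^0(t,\mathbf n)=\frac{\nabla^{\mathbb S}B^\top(t,\mathbf n)}{\sinh t},$$
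where $\nabla^{\mathbb S}$ is the covariant derivative of the unit sphere. The metric is $dt^2+\sinh^2t\,d\mathbf n^2$, so for $t\ne0$
\begin{equation}
m=m^0+(1+\coth t)\,b\,\mathrm{Id},\qquad \dv B=\partial_tb+2b\coth t+\tr m^0.\tag{3.1.1}
\end{equation}

Put $R_t=\int_{\mathbb S}b\,\mathbf n\,d\mathbf n$ and $T_t=\int_{\mathbb S}B^\top d\mathbf n$, and note that $R_{-t}=R_t$. Multiply the second identity in (3.1.1) by $\mathbf n\sinh^2t$ and integrate by parts on $\mathbb S$. This gives
\begin{equation}
\partial_t(\sinh^2t\ R_t)=\sinh t\ T_t+O(\sinh^2t\ \|dF\|).\tag{3.1.2}
\end{equation}
Integrating from $0$, we obtain
\begin{equation}
R_t=O(e^{-t}\|F\|+\|dF\|),\qquad t>0.\tag{3.1.3}
\end{equation}

\subsection{Some lemmas}

\begin{lemma}
For each $K\ge1$ there is a $G$-invariant operator $H_2$, with $\|H_2F\|\le\|F\|$, such that at every point
$$F-dH_2F=2\int_0^\infty\chi_KR_t\,dt+O(K^{-1}\|F\|+K\|dF\|).$$
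\end{lemma}

\begin{proof}
Take $0\le\phi\in C_c^\infty(0,\infty)$ such that $d\mu(r)=4\pi\phi(r)\sinh^2r\,dr$ is a probability measure. Put
$$H_2F(x)=\int\phi(d(x,p))\,I_pF(x)\,d\vol(p).$$
If $p=\exp_x(r\mathbf n)$, the gradient of $d(\cdot,p)$ at $x$ is $-\mathbf n$, and $I_pF(x)$ is dual to
$$\int_0^r\frac{\sinh(r-t)}{\sinh r}\ \mathbf n\times B(t,\mathbf n)\,dt.$$
Differentiate $H_2F$, using $dI_pF=F-I_pdF$ and $\mathbf n\times(\mathbf n\times B)=-B^\top$. We get
$$F-dH_2F=\int_0^\infty\omega(t)T_t\,dt+O(\|dF\|),$$
where
$$\omega(t)=-4\pi\int_t^\infty\phi'(r)\sinh r\,\sinh(r-t)\,dr=\int_t^\infty\frac{\sinh(2r-t)}{\sinh^2r}\,d\mu(r).$$
As the support of $\mu$ moves to infinity, $\omega$ tends to $2e^{-t}$ in $L^1(0,\infty)$. Choose $\phi$ so that the $L^1$ distance is at most $1/K$. We may then replace $\omega$ by $2\chi_Ke^{-t}$, with error $O(K^{-1}\|F\|)$.

Now $e^{-t}/\sinh t=\coth t-1$ has derivative $-1/\sinh^2t$. By (3.1.2) and integration by parts,
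$$\int_0^\infty\chi_Ke^{-t}T_t\,dt=\int_0^\infty\chi_KR_t\,dt-\int_0^\infty\chi_K'e^{-t}\sinh t\ R_t\,dt+O(K\|dF\|).$$
By (3.1.3), the integral containing $\chi_K'$ is $O(e^{-K}\|F\|+\|dF\|)$.
\end{proof}

\begin{lemma}
If $B$ has coefficients in a Hilbert space, then
$$\Big\|\int_{\mathbb R}\chi_K'(t)\,m(t,\cdot)\,dt\Big\|_{L^2(\mathbb S)}\le C\big(K^{-1/2}\|B\|_{C^2}+\|\dv B\|\big).$$
\end{lemma}

\begin{proof}
For $|t|\ge1$ the second fundamental form of the sphere of radius $|t|$ is bounded and parallel. Hence $|(\nabla^{\mathbb S})^2B^\top(t,\cdot)|\le C\sinh^2t\,\|B\|_{C^2}$. For $1\le|t|\le|t'|$, integration by parts on $\mathbb S$ gives
$$|\langle m^0(t),m^0(t')\rangle|
=\frac{|\langle(\nabla^{\mathbb S})^*\nabla^{\mathbb S}B^\top(t),B^\top(t')\rangle|}{|\sinh t\,\sinh t'|}
\le Ce^{|t|-|t'|}\|B\|_{C^2}^2.$$
By Schur's test, every $\psi$ supported in $\{|t|\ge1\}$ satisfies
\begin{equation}
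\Big\|\int\psi\,m^0\,dt\Big\|_{L^2(\mathbb S)}\le C\|\psi\|_{L^2}\|B\|_{C^2}.\tag{3.2.1}
\end{equation}
With $\psi=\chi_K'$, this handles the part $m^0$ of $m$.

For the other part, take $\psi=\frac12(1+\tanh t)\chi_K'$. By (3.1.1),
$$\int\chi_K'(1+\coth t)\,b\,dt=\int\psi\dv B\,dt+\int\psi'b\,dt-\int\psi\tr m^0\,dt.$$
We have $\|\psi\|_{L^1}\le C$, $\|\psi'\|_{L^1}\le C/K$ and $\|\psi\|_{L^2}\le CK^{-1/2}$. Another application of (3.2.1) finishes the proof.
\end{proof}

\subsection{Conclusion}

\begin{proposition}
For each $K\ge1$ there are operators $H$ and $\Psi$ from 2-forms to 1-forms, with $H$ commuting with $G$, which have the following properties. Put $\Psi_g=g_*\Psi g^*$. For every cutoff $\varphi$ and every 2-form $F$ with values in a von Neumann algebra,
\begin{enumerate}
\item[(i)] $\|HF\|\le C\|F\|$ and $\|\Psi_gF(x)\|\le CK\,y_g(x)\|F\|$;
\item[(ii)] $\big\|F-dHF-\int\varphi_g^2\,c_g\wedge\Psi_gF\,dg\big\|\le C(K^{-1}\|F\|+K\|dF\|)$;
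\item[(iii)] $\|(\varphi_g\,d\Psi_gF)_g\|_{\row}\le C(K^{-1/2}\|F\|+\|dF\|)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first smooth $F$. Let $\Delta$ be the Hodge Laplacian. The operator $\int_0^1d^*e^{-s\Delta}ds$ is a homotopy between $1$ and $e^{-\Delta}$. Its kernel is smooth off the diagonal and is $O(d(x,p)^{-2})$ near it. Multiply this kernel by $\chi(d(x,p))$ to get an operator $H_1$, which is bounded for the supremum norm. Then $J=1-dH_1-H_1d$ commutes with $d$ and has a smooth invariant kernel of finite propagation. So the vector field $B$ of $JF$ satisfies
$$\|B\|_{C^2}\le C\|F\|,\qquad\|\dv B\|\le C\|dF\|.$$
Write $B^{(2)}=dz_2(B)$, and define
$$H=H_1+H_2J,\qquad
\Psi F(z,y)=\sum_{j=1}^2\Big(\int_{\mathbb R}\chi_K(t)\,(\partial_jB^{(2)})(z,ye^t)\,dt\Big)dz_j .$$

The frame $(y\partial_1,y\partial_2,y\partial_y)$ is parallel along vertical geodesics, and $\nabla_{e_j}e_3=-e_j$ for $j=1,2$. It follows that $\partial_jB^{(2)}=\langle me_j,e_2\rangle$, with $\mathbf n=e_3$. Also, $\Psi F$ is exact on each horizontal plane. In the frame determined by $g$ at $x$, we therefore have
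\begin{align*}
\Psi_gF&=y_g\sum_{j=1}^2\Big(\int\chi_K\,\langle m(t,e_3)e_j,e_2\rangle\,dt\Big)e_j^\flat,\\
d\Psi_gF&=-y_g\sum_{j=1}^2\Big(\int\chi_K'\,\langle m(t,e_3)e_j,e_2\rangle\,dt\Big)e_3^\flat\wedge e_j^\flat .
\end{align*}
Part (i) follows, because $m=O(\|B\|_{C^1})$.

For (ii), use (2.2.1) and average first over rotations about $e_3$. The integral in (ii) corresponds to the vector
$$\frac12\int_{\mathbb S}\int_{\mathbb R}\chi_K\,(\tr m)\,\mathbf n\,dt\,d\mathbf n.$$
By (3.1.1), $\tr m=2b-\partial_tb+\dv B$. Since $R_t$ and $\chi_K$ are even, this vector is $2\int_0^\infty\chi_KR_t\,dt+O(K\|dF\|)$. Now apply Lemma 3.1 to $JF$, and use $F=JF+dH_1F+H_1dF$.

For (iii), let $\xi$ be a unit vector in a Hilbert space on which the algebra acts. We have $(d\Psi_gF)^*\xi=d\Psi_g(F^*\xi)$. Apply the formula for $d\Psi_g$, (2.2.1) and Lemma 3.2 to $F^*\xi$, and take the supremum over $\xi$.
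\end{proof}

\section{A cocycle for the action on free white noise}

A connection is \emph{admissible} if it takes values in some $\mathcal N_l$ and is equivariant, that is, $A(gv)=\sigma_g(A(v))$ for all tangent vectors $v$ and all $g\in G$.

\subsection{Perturbing a connection}

Let $A$ be admissible, with values in $\mathcal N_{l-1}$. Let $w=(w_g)$ be a family of $\mathcal N_{l-1}$-valued 1-forms, jointly smooth in $g$ and $x$. Assume that each $w_g$ is compactly supported and that $w_{g'g}(g'v)=\sigma_{g'}(w_g(v))$. Define
$$Y(x)=\int w_g(x)P(x,go)\,dZ_l(g)\,P(go,x),\qquad\beta=Y-Y^*.$$
The form $\beta$ is skew-adjoint and equivariant. It is smooth, since Lemma 2.2 allows differentiation under the integral.

Let $\rho$ be an equivariant skew-adjoint 1-form with values in $\mathcal N_{l-1}$. A \emph{step of length $1/N$ with data $(w,\rho)$} replaces $A$ by the admissible connection
$$A+N^{-1/2}\beta+N^{-1}\rho.$$

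\begin{lemma}
Let $\kappa\in\{0,1\}$ and $j\le N$. Suppose that $A_j$ is obtained from $A_0$ by $j$ steps of length $1/N$, each using a new noise. Suppose that in each step the data, the current connection $A$ and its curvature $F$ satisfy
$$\|w\|_{\row},\ \|\rho\|\le r_0\le1,\qquad\|d_Aw\|_{\row}+\|F\|\,\|w\|_{\row}\le r,$$
$$\Big\|d_A\rho-\int w_g\wedge w_g^*\,dg+\kappa F\Big\|\le r.$$
Then $\|A_j-A_0\|\le5r_0$ and $\|F_j-(1-\kappa/N)^jF_0\|\le C(r+N^{-1/2})$.
\end{lemma}

\begin{proof}
The first estimate follows from Lemma 2.2(i). By (2.4.1), a step using $Z_l$ has
$$E_{l-1}(\beta\wedge\beta)=-\int w_g\wedge w_g^*\,dg-\int\tau(w_g^*\wedge w_g)\,dg.$$
The last integral is a $G$-invariant scalar 2-form. It vanishes, because $SO(3)$ fixes no nonzero vector of $\Lambda^2\mathbb R^3$. So the curvature after the step is
$$\Big(1-\frac\kappa N\Big)F+\frac{d_A\beta}{\sqrt N}+\frac{\beta\wedge\beta-E_{l-1}(\beta\wedge\beta)}N+O\Big(\frac rN+N^{-3/2}\Big).$$

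For a constant $\zeta$, Lemma 2.1(i) gives $d_A(P\zeta P^{-1})=[a,P\zeta P^{-1}]$, with $\|a\|\le\|F\|$. Hence the value of $d_AY$ on an orthonormal pair is a sum of five integrals against $Z_l$, each of size at most $r$.

Iterate the recursion for the curvature and evaluate it on a fixed orthonormal pair. The weights $(1-\kappa/N)^i$ are at most $1$. By Lemma 2.2(i), the terms $d_A\beta$ contribute $O(r)$. By Lemma 2.2(ii), the centered quadratic terms contribute $O(N^{-1/2})$.
\end{proof}

\subsection{Removing the curvature}

For $T=H$ or $T=\Psi_g$, define the 1-form
$$T[A](x)=(TF^x)(x).$$
It is smooth, because $F^{x'}(x)$ is jointly smooth in $x$ and $x'$. It is skew-adjoint, because $T$ is real.

\begin{lemma}
If $\|T\omega(x)\|\le M\|\omega\|$ for all $\omega$, then
$$\|d_A(T[A])(x)-d(TF^x)(x)\|\le4M\|F\|^2,$$
where the superscript $x$ is held fixed in the second term.
\end{lemma}

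\begin{proof}
The difference comes from the covariant derivative in the superscript. In a unit direction $v$, this derivative is the 2-form $p\mapsto[a(x,p)(v),F^x(p)]$. Its norm is at most $2\|F\|^2$, by Lemma 2.1. Apply $T$ and antisymmetrize.
\end{proof}

\begin{proposition}
There is $\varepsilon_0>0$ with the following property. If $A_0$ is admissible, $0<\varepsilon\le\varepsilon_0$ and $\|F_0\|\le\varepsilon$, then some admissible $A'$ satisfies
$$\|F'\|\le\varepsilon/2,\qquad\|A'-A_0\|\le C\varepsilon^{1/12}.$$
\end{proposition}

\begin{proof}
Put $\alpha=\varepsilon^{1/12}$ and $K=\alpha^{-4}$, and let $\varphi$ be an $\varepsilon$-cutoff. Perform $N$ steps of length $1/N$. When the current connection is $A$, use the data
$$w_g=\varphi_g\Big(\alpha\,c_g-\frac1{2\alpha}\Psi_g[A]\Big),\qquad\rho=-H[A].$$

Suppose that the current curvature satisfies $\|F\|\le2\varepsilon$. Since $K\varepsilon=\alpha^8$, Proposition 3.1(i) shows that the bracket in $w_g$ is $O(\alpha y_g)$. Thus $\|w\|_{\row}$ and $\|\rho\|$ are at most $C\alpha$.

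In $d_Aw$, the term containing $d\varphi_g$ has row norm $O(\alpha\varepsilon)$, and $dc_g=0$. For the remaining term, use Lemma 4.2 and apply Proposition 3.1(iii) to $F^x$, recalling that $\|dF^x\|\le C\varepsilon^2$. We obtain
$$\|d_Aw\|_{\row}\le C\alpha\varepsilon+C\alpha^{-1}(K^{-1/2}\varepsilon+K\varepsilon^2)\le C\alpha\varepsilon.$$

Since $c_g$ is real and scalar, and $\Psi_g[A]$ is skew-adjoint,
$$w_g\wedge w_g^*=\varphi_g^2\Big(c_g\wedge\Psi_g[A]-\frac1{4\alpha^2}\Psi_g[A]\wedge\Psi_g[A]\Big).$$
By Lemma 4.2 and Proposition 3.1(ii), again applied to $F^x$,
$$\Big\|d_A\rho-\int w_g\wedge w_g^*\,dg+F\Big\|\le C(K^{-1}\varepsilon+K\varepsilon^2+\alpha^{-2}K^2\varepsilon^2)\le C\alpha\varepsilon.$$

So Lemma 4.1 applies with $\kappa=1$, as long as the earlier curvatures are at most $2\varepsilon$. It gives
$$\|F_j\|\le(1-1/N)^j\varepsilon+C(\alpha\varepsilon+N^{-1/2}).$$
Choose $\varepsilon_0$ small, and then $N$ large, so that the last term is at most $\varepsilon/10$. By induction the estimate holds for all $j\le N$. Since $(1-1/N)^N<2/5$, we can take $A'=A_N$.
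\end{proof}

\subsection{A small connection with large holonomy}

\begin{proposition}
For every $\delta>0$ there is $g_0\in G$ with the following property. For all sufficiently small $\eta>0$, some admissible connection satisfies
$$\|A\|\le\delta,\qquad\|F\|\le\eta,\qquad|\tau(P(o,g_0o))|\le\delta.$$
\end{proposition}

\begin{proof}
Fix a small $\alpha\le\delta/5$, and let $\varphi$ be an $\eta$-cutoff. Starting from $A_0=0$, perform $N$ steps with $w_g=\alpha\varphi_gc_g$ and $\rho=0$. We have $w_g\wedge w_g^*=0$. As long as $\|F\|\le\eta$, Lemma 4.1 applies with $\kappa=0$, $r_0=\alpha$ and $r=2\alpha\eta$. If $\alpha$ is below an absolute constant and $N$ is large, induction gives $\|F_j\|\le\eta$ and $\|A_j\|\le\delta$ for all $j\le N$.

Let $\gamma:[0,\ell]\to\mathbb H^3$ be a unit speed geodesic from $o$, with $\ell\ge1$. Define $f_s\in L^2(G)$ and $\psi\ge0$ by
$$f_s(g)=\varphi_g(\gamma(s))\,c_g(\dot\gamma(s)),\qquad\psi=\Big\|\int_0^\ell f_s\,ds\Big\|_{L^2}^2.$$
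By (2.2.1), $\|f_s\|^2=1/3$. Also $\|\partial_sf_s\|\le C$, because $|\nabla dz_1|\le Cy$. The coordinate $z_1$ is monotone along every geodesic, so $f_s(g)f_{s'}(g)\ge0$. Thus $\langle f_s,f_{s'}\rangle$ is always nonnegative, and it is at least $1/6$ when $|s-s'|$ is below an absolute constant. It follows that $\ell/C\le\psi\le\ell^2$.

Consider one step, using $Z_l$, and put $U(s)=P(o,\gamma(s))$ for the connection before the step. The new transport is $V(s)U(s)$, where
$$V(0)=1,\qquad V'(s)=N^{-1/2}V(s)\tilde\beta(s),\qquad\tilde\beta(s)=U(s)\beta(\dot\gamma(s))U(s)^*.$$
By Lemmas 2.1(ii) and 2.2(i), $\tilde\beta(s)=Y_s-Y_s^*+O_\ell(\eta)$, where
$$Y_s=\alpha\int f_s(g)P(o,go)\,dZ_l(g)\,P(go,o).$$
We have $E_{l-1}\tilde\beta(s)=0$, and (2.4.1) gives
$$E_{l-1}(\tilde\beta(s)\tilde\beta(s'))=-2\alpha^2\langle f_s,f_{s'}\rangle+O_\ell(\eta).$$
Expanding $V$ to second order, we find
$$E_{l-1}V(\ell)=1-\alpha^2\psi/N+O_\ell(\eta/N+N^{-3/2}).$$
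Since $U(\ell)\in\mathcal N_{l-1}$, after $N$ steps we have
$$|\tau(P(o,\gamma(\ell)))|\le e^{-\alpha^2\ell/C}+O_\ell(\eta+N^{-1/2}).$$
Choose $\ell$ so that the first term is at most $\delta/2$, and choose $g_0$ with $g_0o=\gamma(\ell)$. Then take $\eta$ small and $N$ large.
\end{proof}

\subsection{Conclusion}

\begin{theorem}
For every $\delta>0$ there are $g_0\in G$ and a norm continuous map $g\mapsto u_g$ from $G$ to the unitary group of $\mathcal N$ such that
$$u_{gg'}=u_g\sigma_g(u_{g'}),\qquad\|u_g-1\|\le\delta\,d(o,go),\qquad|\tau(u_{g_0})|\le\delta.$$
\end{theorem}

\begin{proof}
Apply Proposition 4.2 with $\delta/2$, and then apply Proposition 4.1 repeatedly. This gives admissible connections $A^{(j)}$ with
$$\|F^{(j)}\|\le2^{-j}\eta,\qquad\sum_j\|A^{(j+1)}-A^{(j)}\|\le C\eta^{1/12}.$$
The transports of two connections $A,A'$ from $p$ to $x$ differ by at most $\|A-A'\|\,d(x,p)$. So the transports of the $A^{(j)}$ converge locally uniformly to a continuous equivariant map $P$. By Lemma 2.1(ii), $P(x,x')P(x',p)=P(x,p)$. Hence $u_g=P(o,go)$ satisfies the cocycle identity. The two inequalities hold if $\eta$ is small enough.
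\end{proof}

\section{The 1-bounded entropy of a lattice}

Let $\Gamma$ be a lattice in $G$, and put $\mathsf v=\vol(\Gamma\backslash\mathbb H^3)$. The group $\Gamma$ is finitely presented, residually finite and ICC.

\subsection{Upper bound}

\begin{proposition}
$h(L\Gamma)<\infty$.
\end{proposition}

\begin{proof}
Residually finite groups are sofic. We have $\beta_1^{(2)}(\Gamma)=0$, by \cite{LL} applied to a torsion-free subgroup of finite index. Now use (E3).
\end{proof}

\subsection{Random microstates}

We begin with choices that do not depend on $\Gamma$. Put $\delta=10^{-3}$. Let $Q$ consist of two free generators of a discrete free subgroup of $G$, and their inverses. Theorem 4.1 gives a cocycle $u$ and an element $g_0$ with
$$\|u_q-1\|\le\delta\quad(q\in Q),\qquad|\tau(u_{g_0})|\le\delta.$$
Choose finitely many $\xi_i\in C_c(G;\ell^2_{\mathbb R})$, and a function $f$ of self-adjoint variables $a_i$ which is a $*$-polynomial in the $\exp(\sqrt{-1}\,a_i)$, such that
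$$\|u_{g_0}-f((s(\xi_i))_i)\|_2\le\delta.$$
There is $L_0>0$ such that, in every tracial von Neumann algebra,
$$\|f(a)\|\le L_0,\qquad\|f(a)-f(a')\|_2\le L_0\sum_i\|a_i-a_i'\|_2.$$
Put $L=L_0\sum_i\|\xi_i\|_{L^1}$.

Now let $D$ be a Borel fundamental domain for the left action of $\Gamma$ on $G$. Let $\mu=dg/\mathsf v$ be its probability measure. Choose a relatively compact set $D_0\subset D$ with $\mu(D_0)\ge1-\delta^2$, partitioned into sets $D_1,\ldots,D_n$ of positive measure. By norm continuity, we can arrange that there are $g_i\in D_i$ with $\|u_g-u_{g_i}\|\le\delta$ on $D_i$, for $1\le i\le n$. For $q\in Q\cup\{g_0\}$ put
$$D^q=\{g\in D_0:gq\in\Gamma D_0\},\qquad\text{so that}\quad\mu(D^q)\ge1-2\delta^2.$$
Let $\Sigma$ be a finite generating set of $\Gamma$ which contains every $\gamma$ such that $\gamma D_0$ meets one of these sets $D_0q$.

In $\mathcal N\rtimes\Gamma$, with canonical unitaries $\lambda_\gamma$, put $\theta_\gamma=u_\gamma\lambda_\gamma$. This is a representation of $\Gamma$, and $\tau(\theta_\gamma)=0$ for $\gamma\ne1$. So $(\theta_\gamma)_{\gamma\in\Sigma}$ has the same $*$-distribution as the generators $(\lambda_\gamma)_{\gamma\in\Sigma}$ of $L\Gamma$. If $g\in D_i$ and $gq\in\gamma D_j$, the cocycle identity gives
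\begin{equation}
\|u_{g_i}^*\theta_\gamma u_{g_j}\lambda_\gamma^*-\sigma_g(u_q)\|=\|u_{g_i}^*u_{\gamma g_j}-u_g^*u_{gq}\|\le2\delta.\tag{5.2.1}
\end{equation}

Let $(\zeta_j)$ be an orthonormal basis of $L^2(D;\ell^2_{\mathbb R})$ whose members have relatively compact supports. The $s(\zeta_j)$ form a free semicircular family which is free from $L\Gamma$ and generates $\mathcal N\rtimes\Gamma$ together with it. Let $p_r$ be the projection onto the closed span of $\{\gamma\zeta_j:\gamma\in\Gamma,\ j\le r\}$. Fix $r$ so large that $f_g=f((s(p_rg\xi_i))_i)$ satisfies
\begin{equation}
\|f_g-\sigma_g(u_{g_0})\|_2\le2\delta\qquad(g\in D_0).\tag{5.2.2}
\end{equation}

Let $\pi=\pi_k$ run through the regular representations of the quotients of $\Gamma$ by a decreasing sequence of finite index normal subgroups with trivial intersection. Here $k$ is the dimension, and all limits in $k$ are taken along this sequence. Let $S=(S_j)$ be independent $k\times k$ GUE matrices with $\mathbb E\tau_k(S_j^2)=1$. By asymptotic freeness \cite[Theorem 5.4.5]{AGZ}, the joint $*$-moments of $\pi$ and $S$ converge in probability to those of $\lambda$ and $(s(\zeta_j))$. Put
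$$S(\xi)=\sum_{\gamma\in\Gamma}\sum_{j\le r}\langle\xi,\gamma\zeta_j\rangle\,\pi(\gamma)S_j\pi(\gamma)^*,\qquad f_g(S)=f((S(g\xi_i))_i).$$

Fix a neighborhood $\mathcal O$ of the $*$-distribution of $(\lambda_\gamma)_{\gamma\in\Sigma}$. Approximate the unitaries $\theta_\gamma$ ($\gamma\in\Sigma$) and $u_{g_i}$ ($1\le i\le n$) in $\|\cdot\|_2$ by exponentials of skew-adjoint polynomials in $\lambda$ and the $s(\zeta_j)$. Evaluating these at $(\pi,S)$ gives random unitaries $\Theta_\gamma$ and $U_i$. For $g\in D_i$ and $gq\in\gamma D_j$, put
$$V(g,q)=U_i^*\Theta_\gamma U_j\pi(\gamma)^*.$$
Call a sample $S$ \emph{good} if $\Theta\in\Omega_k(\mathcal O)$ and
\begin{equation}
\|V(g,q)-1\|_2\le4\delta\quad(q\in Q,\ g\in D^q),\qquad
\int_{D^{g_0}}\|V(g,g_0)-f_g(S)\|_2^2\,d\mu\le25\delta^2.\tag{5.2.3}
\end{equation}
The first condition in (5.2.3) involves only finitely many matrices, and the integrand in the second is uniformly bounded. So, by (5.2.1) and (5.2.2), we can choose the approximations so that $S$ is good with probability tending to $1$.

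\subsection{Some lemmas}

Below, the norm of a matrix-valued function $W$ on a subset of $D$ is $(\int\|W(g)\|_2^2\,d\mu)^{1/2}$. We write $\mathbf f(S)$ for the function $g\mapsto f_g(S)$ on $D^{g_0}$.

\begin{lemma}
For all large $k$, and every fixed $B:D^{g_0}\to M_k(\mathbb C)$ of norm at most $1$,
$$\mathbb P\big(\operatorname{Re}\langle\mathbf f(S),B\rangle\ge3/4\big)\le\exp\big(-k^2\mathsf v/(8L^2)\big).$$
\end{lemma}

\begin{proof}
Let $S'$ be an independent copy of $S$. By asymptotic freeness and (5.2.2),
$$\|\mathbb Ef_g(S)\|_2^2=\mathbb E\,\tau_k\big(f_g(S)f_g(S')^*\big)\longrightarrow|\tau(f_g)|^2\le9\delta^2.$$
By dominated convergence, $\|\mathbb E\mathbf f(S)\|\le1/4$ for large $k$.

Put $\hat S(g)=\sum_{\gamma}\sum_{j\le r}\zeta_j(\gamma^{-1}g)\otimes\pi(\gamma)S_j\pi(\gamma)^*$. The norm of $\hat S(g)$ is $\Gamma$-invariant, and
$$\int_D\|\hat S(g)\|^2\,d\mu=\frac1{\mathsf v}\sum_{j\le r}\|S_j\|_2^2,\qquad S(g\xi)=\int\langle\xi(g'),\hat S(gg')\rangle\,dg'.$$
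The measure $\mu$ on $\Gamma\backslash G$ is right invariant. By Minkowski's inequality, the linear map $(S_j)_{j\le r}\mapsto(S(g\xi))_{g\in D}$ therefore has norm at most $\|\xi\|_{L^1}\mathsf v^{-1/2}$. Hence $\mathbf f$ is $L\mathsf v^{-1/2}$-Lipschitz.

The density of $(S_j)_{j\le r}$ is proportional to $\exp(-\frac12k^2\sum\|S_j\|_2^2)$. By Gaussian concentration \cite{Le}, an $L'$-Lipschitz function exceeds its mean by $t$ with probability at most $\exp(-k^2t^2/(2L'^2))$. Take $t=1/2$.
\end{proof}

Let $\mathcal E_k$ be the space of functions $W:G\to M_k(\mathbb C)$ which are constant on each $D_i$ ($1\le i\le n$), vanish outside $\Gamma D_0$, and satisfy $W(\gamma g)=\pi(\gamma)W(g)\pi(\gamma)^*$. Let $\mathcal W_k$ be the set of $W\in\mathcal E_k$ which are unitary on $D_0$ and satisfy
$$\|W(gq)-W(g)\|_2\le10\delta\qquad(q\in Q,\ g\in D^q).$$

\begin{lemma}
The set $\mathcal W_k$ has a $50\delta$-dense subset $\mathcal W_k'$ of cardinality $e^{o(k^2)}$.
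\end{lemma}

\begin{proof}
Let $T_k$ be the compression to $\mathcal E_k$ of the operator $W\mapsto\frac14\sum_{q\in Q}W(\cdot\,q)$. It is a self-adjoint contraction. It is the image under $\operatorname{Ad}\pi_k$ of the fixed element of $M_n(\mathbb C\Gamma)$ with entries
$$\frac1{4\sqrt{\mu(D_i)\mu(D_j)}}\sum_{q\in Q}\sum_{\gamma\in\Gamma}\mu\{g\in D_i:gq\in\gamma D_j\}\,\gamma.$$
In the regular representation of $\Gamma$, this element is a compression of the same averaging operator on $L^2(G)$. The discrete free group generated by $Q$ acts there by a multiple of its regular representation, so the norm is at most $\sqrt3/2$ by \cite{Ke}.

The normalized characters of $\operatorname{Ad}\pi_k$ converge to the regular character. So the spectral distributions of the $T_k$ converge to a measure supported in $[-\sqrt3/2,\sqrt3/2]$. Hence the spectral subspace $\mathcal L_k$ of $T_k$ for $[9/10,1]$ has dimension $o(k^2)$.

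For $W\in\mathcal W_k$,
$$\langle(1-T_k)W,W\rangle=\frac18\sum_{q\in Q}\|W(\cdot\,q)-W\|^2\le\frac12(100\delta^2+8\delta^2).$$
Thus $W$ is within $\sqrt{540}\,\delta<24\delta$ of the unit ball of $\mathcal L_k$. That ball has a $\delta$-net of size at most $(3/\delta)^{2\dim\mathcal L_k}$. Choose one element of $\mathcal W_k$ from each $25\delta$-ball around a net point which meets $\mathcal W_k$.
\end{proof}

\subsection{Lower bound}

\begin{proposition}
$h(L\Gamma)\ge\mathsf v/(8L^2)$.
\end{proposition}

\begin{proof}
Consider a $\delta$-orbit ball which contains the tuple $\Theta^\circ$ of some good sample $S^\circ$, and fix this sample. Let $S$ be any good sample whose tuple $\Theta$ is in the same ball. There is a unitary $w$ with $\|\Theta_\gamma w-w\Theta_\gamma^\circ\|_2\le2\delta$ for all $\gamma\in\Sigma$. Define $W\in\mathcal E_k$ by $W=U_i^*wU_i^\circ$ on $D_i$.

If $g\in D_i$ and $gq\in\gamma D_j$, then
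\begin{equation}
V(g,q)W(gq)-W(g)V^\circ(g,q)=U_i^*(\Theta_\gamma w-w\Theta_\gamma^\circ)U_j^\circ\pi(\gamma)^*,\tag{5.4.1}
\end{equation}
and the right side has $\|\cdot\|_2$-norm at most $2\delta$. For $q\in Q$, this and (5.2.3) show that $W\in\mathcal W_k$. Choose $W'\in\mathcal W_k'$ within $50\delta$ of $W$, and put
$$B(g)=W'(g)V^\circ(g,g_0)W'(gg_0)^*,\qquad g\in D^{g_0}.$$
By (5.2.3), and (5.4.1) with $q=g_0$,
$$\|\mathbf f(S)-B\|\le5\delta+2\delta+100\delta.$$
Since $B$ is unitary-valued,
$$\operatorname{Re}\langle\mathbf f(S),B\rangle\ge1-2\delta^2-107\delta>3/4.$$

With $S^\circ$ fixed, Lemma 5.2 leaves only $e^{o(k^2)}$ possibilities for $B$. By Lemma 5.1, the probability that $S$ is good and $\Theta$ lies in the given orbit ball is at most
$$\exp\big(-k^2\mathsf v/(8L^2)+o(k^2)\big),$$
uniformly in the ball. Any covering of $\Omega_k(\mathcal O)$ accounts for all good samples, and these have probability tending to $1$. Therefore
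$$\limsup_{k\to\infty}\frac{\log\nu_{\rm orb}(\Omega_k(\mathcal O),\delta)}{k^2}\ge\frac{\mathsf v}{8L^2}.$$
Since $\mathcal O$ was arbitrary, (E1) gives the result.
\end{proof}

\subsection{Conclusion}

The constant $L$ was chosen independently of $\Gamma$. So Propositions 5.1 and 5.2 prove the main theorem, with $c=1/(8L^2)$.

\begin{theorem}
There is $c>0$ such that every lattice $\Gamma$ in $PSL_2(\mathbb C)$ satisfies
$$c\cdot\vol(\Gamma\backslash\mathbb H^3)\le h(L\Gamma)<\infty.$$
\end{theorem}

\section{Fundamental groups and isomorphism classes}

\begin{theorem}
Let $\Gamma$ be a lattice in $PSL_2(\mathbb C)$. Then the amplifications $(L\Gamma)^t$, $t>0$, are pairwise non-isomorphic. In particular, $\mathcal F(L\Gamma)=\{1\}$.
\end{theorem}

\begin{proof}
By (E2) and Theorem 5.1, the numbers $h((L\Gamma)^t)=t^{-2}h(L\Gamma)$ are all different. This is the criterion of \cite[Corollary 1.4]{HJK}.
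\end{proof}

\begin{theorem}
Let $M$ be a II$_1$ factor. The lattices $\Lambda$ in $PSL_2(\mathbb C)$ with $L\Lambda\cong M$ have bounded covolume. They include only finitely many conjugacy classes of arithmetic lattices, and only finitely many subgroups of any given lattice $\Gamma$. Hence the finite index subgroups of $\Gamma$ have infinitely many non-isomorphic factors.
\end{theorem}

\begin{proof}
If such a lattice exists, Theorem 5.1 shows that $h(M)$ is finite and that all the covolumes are at most $h(M)/c$. By Borel's theorem \cite{Bo}, there are only finitely many conjugacy classes of arithmetic lattices of bounded covolume.

For subgroups of $\Gamma$, the covolume is proportional to the index, and $\Gamma$ has finitely many subgroups of each index. Finally, $\Gamma$ is infinite and residually finite, so it has subgroups of arbitrarily large finite index.
\end{proof}

\begin{remark}
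The proof gives no useful value of $c$, and it does not distinguish lattices of nearly equal covolume. We do not know whether $h(L\Gamma)/\vol(\Gamma\backslash\mathbb H^3)$ is the same for all lattices.
\end{remark}

\end{document}
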